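\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{construction}[thm]{Construction}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\F}{\mathcal{F}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator*{\Res}{Res}

\begin{document}

\title[Skein valued mutation and Painlev\'e equations of type $E_8$]{Skein valued mutation and the general solution \\ of the Painlev\'e equations of type $E_8$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
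We give explicit two-parameter tau functions for the elliptic Painlev\'e equation and for the $q$-Painlev\'e equation of type $E_8^{(1)}$. In both cases the main point is a hidden $W(E_8)$ symmetry, which we prove by mutation.

For the $q$-difference equation, the tau function is a formal series built from a trace of HOMFLYPT skein dilogarithms, and the symmetry comes from four skein-valued cluster transformations. For the elliptic equation, it is a sum over quadruples of strict partitions, and converges for almost every step size.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Lambda$ be the root lattice of type $E_8$, with its form $(\cdot|\cdot)$ and Weyl group $W$. A \emph{frame} is an orthonormal triple $a,b,c \in \Lambda\otimes\C$ such that $a\pm b$, $b \pm c$, $c\pm a$ all lie in $\Lambda$. Fix a step $\delta \neq 0$, and let $[z]$ be either the Weierstrass function $\sigma(z)$ or $q^{z/2}-q^{-z/2}$. A \emph{tau function} is a function of $x\in\Lambda\otimes\C$ which satisfies, for every frame,
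\begin{equation}\label{hirota}
[(b\pm c|x)]\,\tau(x\pm\delta a)+[(c\pm a|x)]\,\tau(x\pm\delta b)+[(a\pm b|x)]\,\tau(x\pm\delta c)=0 .
\end{equation}
Here a factor containing $\pm$ stands for the product over both signs.

The system \eqref{hirota} is due to Ohta, Ramani and Grammaticos \cite{ORG}; we follow the formulation of \cite{Noumi}. For the two choices of $[z]$, it is the bilinear form of the elliptic Painlev\'e equation and of the $q$-Painlev\'e equation of type $E_8^{(1)}$ \cite{KMNOY}. These are the top two entries in Sakai's classification \cite{Sakai}, and the other Painlev\'e equations are their degenerations. They are of second order, so a general solution has two parameters, beyond the trivial rescalings of $\tau$.

\vspace{2mm}
In this article we write down such solutions. We call the parameters $s$ and $Q$. For the $q$-difference equation, with $\delta=1$, the formula is
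\begin{equation}\label{q formula}
\tau(x)=\sum_{n\in\Z} s^n\, Q^{n^2/2}\, q^{n^3/6-n(x|x)/2}\, Z(q^nQ,x),
\end{equation}
where $Z(Q,x)$ is the sum over triples of partitions in Definition \ref{def Z}. For the elliptic equation it is
\begin{equation}\label{elliptic formula}
\tau(x)=\sum_{d\ge0} Q^d\, Z_d(x)\,\Big[s-\frac{(x|x)}{2\delta}+d\delta\Big],
\end{equation}
where $Z_d(x)$ is the finite sum of ratios of sigma functions in Definition \ref{def Zd}. Theorems \ref{q theorem} and \ref{elliptic theorem} say that these series satisfy all the equations \eqref{hirota}, for arbitrary $x$. The elliptic series converges for almost every $\delta$ (Theorem \ref{convergence}), and in both cases the two parameters are independent (Proposition \ref{parameters}).

\vspace{2mm}
Formulas of the shape \eqref{q formula} are known as Kyiv formulas. The first was found for Painlev\'e VI by Gamayun, Iorgov and Lisovyy \cite{GIL}, and derived in \cite{ILT}. A $q$-analogue was proposed in \cite{BS}. Jimbo, Nagoya and Sakai \cite{JNS} proved one for $q$-Painlev\'e VI, which has type $D_5^{(1)}$, and its degenerations were treated in \cite{MN}. Such formulas have been expected throughout Sakai's list, with $Z$ a topological string partition function \cite{BGT, BGM}; see also \cite{MY}. To our knowledge, none has been obtained in type $E_8$. There, the tau functions previously known in closed form are special solutions, notably the hypergeometric ones, which live on particular hyperplanes in $x$ \cite{KMNOY, Rains-rec, Masuda, Noumi}.

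\vspace{2mm}
For one well-chosen frame, \eqref{hirota} will follow from a free fermion calculation. The other frames are its images under $W$. So the real issue is that $Z$ and $Z_d$ should be $W$-invariant, while their definitions only display the subgroups $W(A_8)$ and $W(D_8)$.

We find the missing reflection using an idea of Scharitzer and Shende \cite{SS}. They show that disk surgery on a Legendrian surface, along a curve $\gamma$, changes its skein-valued operator equations by the \emph{skein-valued cluster transformation}
\begin{equation}\label{cluster}
\mathbf{A}'\,\E(\gamma)=\E(\gamma)\,\mathbf{A},
\end{equation}
where $\E$ is the lift of the exponentiated $q$-dilogarithm to the HOMFLYPT skein. Two features of their work matter here.

The first is that either orientation of $\gamma$ may be used in \eqref{cluster}, and the two choices differ by a Dehn twist \cite[Sections 7 and 9]{SS}. Thus $\E(\gamma)\E(-\gamma)$ behaves as a Dehn twist made of two separately movable halves. Our $Z$ is a trace of eleven such products. We split one, carry its halves around the trace in opposite directions, and reassemble them on a new curve. After four such mutations, the missing reflection is visible.

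The second is that when operator equations have a unique solution, an intertwiner as in \eqref{cluster} carries that solution from one side of a mutation to the other \cite[Section 8]{SS}. This is how we treat the elliptic case. We encode the $Z_d$ in the unique solution of a system of linear equations, and intertwine the systems for $x$ and its reflection by an elliptic deformation of a ratio of two dilogarithms.

We use no holomorphic curves; the cases of \eqref{cluster} which we need are proved directly.

\begin{remark}
Let us say what is not proved. We treat \eqref{q formula} only as a formal series. Also, our $Z$ and $Z_d$ are defined by explicit sums. We expect them to equal the topological string partition functions of the local del Pezzo surface of degree one and of the local rational elliptic surface, but we check this only to first order, in Appendix \ref{counting}. No result of the article depends on this identification.
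\end{remark}

\section{The skein dilogarithm on Fock space}

Through Section \ref{sec q}, we fix $q=e^\hbar$, not a root of unity, and put $q^z=e^{\hbar z}$, $[z]=q^{z/2}-q^{-z/2}$ and $\delta=1$.

Let $\F=\bigoplus_n\F_n$ be the infinite wedge space on vectors $e_k$, $k\in\Z+\frac12$; see \cite{MJD, OP}. The summand $\F_n$ has a basis
$$|\lambda,n\rangle=e_{n+\lambda_1-1/2}\wedge e_{n+\lambda_2-3/2}\wedge\cdots$$
indexed by partitions. We write $\psi_k$ for wedging with $e_k$, $\psi_k^*$ for its adjoint, and $\Sigma$ for the shift $|\lambda,n\rangle\mapsto|\lambda,n+1\rangle$. Let $J,H,K$ be the sums of the normal ordered products ${:}\psi_k\psi_k^*{:}$ with coefficients $1$, $k$, $k^2/2$. Their eigenvalues on $|\lambda,n\rangle$ are
\begin{equation}\label{eigenvalues}
n,\qquad |\lambda|+\frac{n^2}2,\qquad \mathrm{cn}(\lambda)+n|\lambda|+\frac{n^3}6-\frac n{24},
\end{equation}
where $\mathrm{cn}(\lambda)$ is the sum of the contents of the boxes.

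For $(r,d)\in\Z^2\setminus0$, let
$$P_{r,d}=\sum_k q^{d(k+r/2)}\,{:}\psi_{k+r}\psi_k^*{:}\,,$$
with the constant $1/[d]$ added if $r=0$. This operator raises $H$ by $r$. By a \emph{curve} we mean a triple $\gamma=(r,d;y)\in\Z^2\times\C$ with $(r,d)\ne0$. We put
$$P_\gamma=Q^dq^yP_{r,d},\qquad \langle(r,d;y),(r',d';y')\rangle=dr'-rd'.$$
Whenever $\alpha+\beta$ is again a curve, we have \cite[Section 2.2]{OP}
\begin{equation}\label{commutator}
P_\alpha P_\beta-P_\beta P_\alpha=[\langle\alpha,\beta\rangle]\,P_{\alpha+\beta}.
\end{equation}
These are the relations of the HOMFLYPT skein algebra of the torus \cite{MS}. (For opposite curves there is a central term on $\F$, which we will not meet.) Up to conventions, the skein dilogarithm inserted along $\gamma$ is \cite{ES, Nakamura}
$$\E(\gamma)=\exp\Big(\sum_{k\ge1}\frac{(-1)^{k-1}}{k\,[k]}P_{k\gamma}\Big)=\sum_{m\ge0}\E_m(\gamma).$$
Here $\E_m(\gamma)$ is the part of degree $m$, when $P_{k\gamma}$ is given degree $k$. It is a polynomial in commuting operators $P_{k\gamma}$.

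The following is \eqref{cluster} on the torus, for the two orientations of $\gamma$.

\begin{lemma}\label{two orientations}
Let $\gamma$ have $r>0$, and suppose $n=\langle\alpha,\gamma\rangle>0$. Write $t$ for the map $P_\beta\mapsto P_{\beta+\gamma}$, and $p_n(t)=\prod_{i=1}^n(1+q^{(n+1)/2-i}\,t)$. Then
$$P_\alpha\,\E(\gamma)=\E(\gamma)\,\big(p_n(t)P_\alpha\big),\qquad \E(-\gamma)\,P_\alpha=\big(p_n(t^{-1})P_\alpha\big)\,\E(-\gamma).$$
\end{lemma}
\begin{proof}
On the span of the $P_{\alpha+j\gamma}$, the commutator with $P_{k\gamma}$ acts as $-[kn]t^k$, for every $k\ne0$. Now exponentiate, using
$$\log p_n(t)=\sum_{k\geq 1}\frac{(-1)^{k-1}[kn]}{k\,[k]}\,t^k. \qedhere$$
\end{proof}

A \emph{block} is a finite list $B$ of curves which share the same $(r,d)$, with $r>0$. Its \emph{slope} is $d/r$. We allow empty blocks, of any slope. We define
$$\Theta(B)=\prod_{\gamma\in B}\E(\gamma)\prod_{\gamma\in B}\E(-\gamma),\qquad G=Q^Hq^K.$$
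In $\Theta(B)$ the factors lowering $H$ act first, so each matrix entry is a finite sum.

\begin{corollary}\label{twist}
Suppose $n=\langle\alpha,\gamma\rangle>0$ for $\gamma\in B$. Then
$$\Theta(B)\,\E_m(\alpha)=\E_m\Big(\alpha-n\sum_{\gamma\in B}\gamma\Big)\,\Theta(B).$$
Also, $G\,\E_m(r,d;y)=\E_m(r,d+r;y)\,G$ for every curve $(r,d;y)$.
\end{corollary}
\begin{proof}
Put $\beta=\alpha-n\sum\gamma$. In $\Theta(B)P_\alpha$ and in $P_\beta\Theta(B)$, use Lemma \ref{two orientations} to bring $P$ to the middle of $\Theta(B)$. The results agree, since $p_n(t^{-1})=t^{-n}p_n(t)$. The same holds for $k\alpha$ and $k\beta$ with $k>0$, and the first claim follows. The second follows from $(k+r)^2/2-k^2/2=r(k+r/2)$.
\end{proof}

\begin{remark}
For a block consisting of one curve with $(r,d)=(1,0)$, this is the shift symmetry of Nakatsu and Takasaki \cite{NT}.
\end{remark}

\section{A trace invariant under mutation}

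Let $B_1,\dots,B_k$ be blocks with slopes $0\le\mu_1<\dots<\mu_k<1$. We put
$$Z(B_1,\dots,B_k)=\Tr_{\F_0}\big(G\,\Theta(B_1)\cdots\Theta(B_k)\big),$$
meaning the sum, over $k$-tuples of partitions, of products of matrix entries. We have $\Theta(B_i)=Q^{\mu_iH}\Theta^0(B_i)Q^{-\mu_iH}$, where $\Theta^0$ denotes the value at $Q=1$. So the trace equals
\begin{equation}\label{propagators}
\Tr_{\F_0}\big(q^KQ^{(1+\mu_1-\mu_k)H}\,\Theta^0(B_1)\,Q^{(\mu_2-\mu_1)H}\cdots Q^{(\mu_k-\mu_{k-1})H}\,\Theta^0(B_k)\big).
\end{equation}
All the coefficients of $H$ here are positive. Hence each power of $Q$ receives finitely many terms, and the trace lies in $1+Q\,\C[[Q]]$. An operator $\E_m(\alpha)$ shifts $H$ by a fixed amount, so the trace remains defined, and cyclic, when finitely many of these are inserted.

We realize $\Lambda\otimes\C$ as $\{x\in\C^9:\sum x_j=0\}$, with $\Lambda$ spanned by the $\epsilon_i-\epsilon_j$ and by the root
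$$\rho=\epsilon_7+\epsilon_8+\epsilon_9-\tfrac13(\epsilon_1+\dots+\epsilon_9).$$
Then $W$ is generated by $S_9$ and the reflection in $\rho$.

\begin{definition}\label{def Z}
Let $\ell_j=(1,0;x_j)$, $\gamma_1=(3,1;0)$ and $\gamma_2=(3,2;0)$, and let $L(x)=\{\ell_1,\dots,\ell_9\}$. We define $Z(Q,x)=Z(L(x),\{\gamma_1\},\{\gamma_2\})$. Explicitly,
$$Z(Q,x)=\sum_{\lambda,\mu,\nu}Q^{(|\lambda|+|\mu|+|\nu|)/3}\,q^{\mathrm{cn}(\lambda)}\,\langle\lambda|\Theta^0(L(x))|\mu\rangle\,\langle\mu|\Theta^0(\gamma_1)|\nu\rangle\,\langle\nu|\Theta^0(\gamma_2)|\lambda\rangle .$$
\end{definition}

Let us describe mutation. For $\gamma\in B$, we have
$$\Theta(B)=\sum_{m,m'}\E_m(\gamma)\,\Theta(B\setminus\gamma)\,\E_{m'}(-\gamma),$$
and the sum is finite in each matrix entry. The trace is therefore a $Q$-adically convergent sum of traces indexed by $(m,m')$. In each of them we move $\E_m(\gamma)$ to the left and $\E_{m'}(-\gamma)$ to the right, by Corollary \ref{twist} and cyclicity. Suppose they arrive on the two sides of another block $B'$, as $\E_{m'}(\gamma')\,\Theta(B')\,\E_m(-\gamma')$, where $B'\cup\gamma'$ is a block. Summing again, we find that the trace is unchanged when $\gamma$ is deleted from $B$ and $\gamma'$ is added to $B'$. We now drop the subscripts $m,m'$.

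\begin{theorem}\label{q invariance}
The series $Z(Q,x)$ is $W$-invariant.
\end{theorem}
\begin{proof}
It is visibly $S_9$-invariant. Put $p=(\rho|x)=x_7+x_8+x_9$, and
$$\ell_j'=(2,1;-x_j),\qquad \gamma_2'=(3,1;-p).$$

We first mutate at $\ell_j$. Since $\langle(1,1;x_j),\gamma_2\rangle=1$ and $\langle\ell_j',\gamma_1\rangle=1$, Corollary \ref{twist} gives
\begin{gather*}
G\,\E(\ell_j)=\E(1,1;x_j)\,G,\qquad \Theta(\gamma_2)\,\E(1,1;x_j)=\E(-\ell_j')\,\Theta(\gamma_2),\\
\E(-\ell_j)\,\Theta(\gamma_1)=\Theta(\gamma_1)\,\E(\ell_j').
\end{gather*}
So the two halves meet in a block of slope $1/2$, between $\gamma_1$ and $\gamma_2$. We do this for $j=7,8,9$ in turn. Writing $L'=\{\ell_1,\dots,\ell_6\}$ and $L''=\{\ell'_7,\ell'_8,\ell'_9\}$, we obtain
$$Z(Q,x)=Z(L',\{\gamma_1\},L'',\{\gamma_2\}).$$

Next we mutate at $\gamma_2$. We have $\langle\gamma_2,\ell'_j\rangle=1$ and $\langle\gamma_2',\ell_j\rangle=1$. Using also $\sum x_j=0$, we get
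\begin{gather*}
\Theta(L'')\,\E(\gamma_2)=\E(-\gamma_2')\,\Theta(L''),\\
\E(-\gamma_2)\,G=G\,\E(-3,1;0),\qquad \E(-3,1;0)\,\Theta(L')=\Theta(L')\,\E(\gamma_2').
\end{gather*}
This time the halves meet in the block of $\gamma_1$. Thus
\begin{equation}\label{second chart}
Z(Q,x)=Z(L',\{\gamma_1,\gamma_2'\},L'').
\end{equation}

The reflection in $\rho$ adds $p/3$ to $x_1,\dots,x_6$, subtracts $2p/3$ from $x_7,x_8,x_9$, and negates $p$. On the curves in \eqref{second chart}, this is the substitution $(r,d;y)\mapsto(r,d;y+rp/3)$, together with an exchange of the two members of the middle block. The exchange does nothing. The substitution is conjugation by $q^{pH/3}$, which commutes with $G$ and so preserves the trace.
\end{proof}

\begin{remark}
At the level of the quantum torus, conjugation by dilogarithms was used to produce the Weyl symmetries of quantum curves in \cite{MoY}. For the trace $Z$, it is the skein-valued transformation which is needed.
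\end{remark}

\section{The $q$-Painlev\'e equation}\label{sec q}

The following reduction is standard \cite{Noumi}, and applies to both choices of $[z]$.

\begin{lemma}\label{one frame}
A $W$-invariant function which satisfies \eqref{hirota} for one frame and all $x$ is a tau function.
\end{lemma}
\begin{proof}
Up to an overall sign, \eqref{hirota} is unaffected by permuting $a,b,c$ or changing their signs. Use the model
\begin{equation}\label{D8 model}
\Lambda=\Big\{x\in\Z^8\cup(\Z+\tfrac12)^8:\ \sum x_j\in2\Z\Big\}.
\end{equation}
The vector $2a\in\Lambda$ has square $4$, and $W$ is transitive on such vectors, so we may assume $a=\epsilon_1$. Then $a+b$ and $a+c$ are roots with first coordinate $1$. Hence $b$ and $c$ are coordinate vectors up to sign, and a permutation takes them to $\epsilon_2,\epsilon_3$.
\end{proof}

\begin{theorem}\label{q theorem}
For $q$ not a root of unity, the series \eqref{q formula} satisfies \eqref{hirota}, for all frames and all $x$, in $\C[s^{\pm1}][[Q^{1/2}]]$.
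\end{theorem}
\begin{proof}
By Theorem \ref{q invariance} and Lemma \ref{one frame}, it is enough to treat the frame
$$a=\tfrac12(\epsilon_1+\epsilon_2-\epsilon_3-\epsilon_4),\quad b=\tfrac12(\epsilon_1-\epsilon_2+\epsilon_3-\epsilon_4),\quad c=\tfrac12(\epsilon_1-\epsilon_2-\epsilon_3+\epsilon_4)$$
in $\C^9$. Let $x^+=x+\frac12(\epsilon_1+\dots+\epsilon_4)$. The six arguments of $\tau$ in \eqref{hirota} are the points $x^{ij}=x^+-\epsilon_i-\epsilon_j$, for $1\le i<j\le4$.

We first write $\tau$ as a trace over all of $\F$. For $r\neq0$ we have $\Sigma^{-n}P_{r,d}\Sigma^n=q^{nd}P_{r,d}$. With \eqref{eigenvalues}, this gives
\begin{equation}\label{charge}
\Tr_{\F_n}\big(G\,\Theta(L(x))\,\Theta(\gamma_1)\Theta(\gamma_2)\big)=Q^{n^2/2}q^{n^3/6-n/24}Z(q^nQ,x).
\end{equation}

Next we express the shifts of $x$ by fermions. On $\F_n$, the boson-fermion correspondence \cite{MJD} reads
$$\psi(z):=\sum_kz^{k-1/2}\psi_k=z^n\,\Sigma\,\exp\Big(\sum_{k\ge1}\frac{z^k}kP_{k,0}\Big)\exp\Big(-\sum_{k\ge1}\frac{z^{-k}}kP_{-k,0}\Big).$$
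Put $z_i=-q^{x_i}$. The two exponentials in $\psi(z_i)$ are exactly the factors by which $\E(1,0;y)$ and $\E(-1,0;-y)$ change when $y$ goes from $x_i+\frac12$ to $x_i-\frac12$. Write $\Theta(L(x^+))=\Gamma_-\Gamma_+$, where $\Gamma_-$ collects the raising factors, and put $\psi_{ij}=\psi(z_i)\psi(z_j)$. Normal ordering $\psi_{ij}$ produces the usual factor $1-z_j/z_i$. So on $\F_n$,
$$\Sigma^{-2}\,\Gamma_-\psi_{ij}\Gamma_+=(z_i-z_j)\,q^{n(x_i+x_j)}\,\Theta(L(x^{ij})).$$
The quantity $x_i+x_j+(x^{ij}|x^{ij})/2$ does not depend on $i,j$. By \eqref{charge}, there is therefore a constant multiple $s'$ of $s$ such that
$$T_{ij}:=\Tr_\F\big(s'^{J}G\,\Sigma^{-2}\,\Gamma_-\psi_{ij}\Gamma_+\,\Theta(\gamma_1)\Theta(\gamma_2)\big)=(z_i-z_j)\,\tau(x^{ij}).$$

Finally we apply Wick's theorem, in the following form. The operator $\mathsf C=\sum_k\psi_k\otimes\psi_k^*$ on $\F\otimes\F$ preserves the eigenspaces of $H\otimes1+1\otimes H$, which are finite dimensional. It commutes with every $P_\gamma\otimes1+1\otimes P_\gamma$, and with $M\otimes M$ for each factor $M$ of the above word other than $\psi_{ij}$. Take the tensor square of the word, and in place of $\psi_{ij}\otimes\psi_{ij}$ insert a commutator $\Phi\mathsf C-\mathsf C\Phi$. The trace converges as in \eqref{propagators}, and vanishes by cyclicity. For $\Phi=\psi(z_1)\otimes\psi(z_2)\psi(z_3)\psi(z_4)$, the anticommutation relations give
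$$\Phi\mathsf C-\mathsf C\Phi=\psi_{12}\otimes\psi_{34}-\psi_{13}\otimes\psi_{24}+\psi_{14}\otimes\psi_{23}.$$
Hence $T_{12}T_{34}-T_{13}T_{24}+T_{14}T_{23}=0$. After division by $q^{(x_1+x_2+x_3+x_4)/2}$, this is \eqref{hirota}.
\end{proof}

\begin{remark}
The principle that summing over the fermion charge in a loop turns topological string amplitudes into tau functions goes back to \cite{ADKMV}.
\end{remark}

\section{An elliptic wavefunction}

From now on $[z]=\sigma(z)$ is the sigma function of a lattice $\Omega$, and we use the model \eqref{D8 model}, so $x\in\C^8$. Recall that $[z]$ is odd, has derivative $1$ at the origin, and satisfies
\begin{equation}\label{quasi}
[z+\lambda]=\pm e^{\eta(\lambda)(z+\lambda/2)}[z],\qquad\lambda\in\Omega .
\end{equation}
The sign is $+$ exactly when $\lambda\in2\Omega$. The map $\eta$ is additive, and we extend it to $\frac12\Omega$. We assume that $\delta$ is not torsion in $\C/\Omega$, and put
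$$h=\delta/2,\qquad \{k\}!=[\delta][2\delta]\cdots[k\delta].$$

Fix four representatives $\omega$ of $\frac12\Omega/\Omega$, one of them zero. The points $\omega+kh$, for $k\in\Z$, are distinct modulo $\Omega$. Let
$$[t]_\omega=e^{-\eta(\omega)(t+\omega/2)}[t+\omega],\qquad N_\omega(t)=\prod_{j=1}^8[t+x_j]_\omega .$$
By \eqref{quasi}, the function $[t]_\omega$ is odd for $\omega=0$ and even otherwise. To a pair $\alpha=(\omega,k)$ with $k\ge1$ we attach two points and a weight:
$$u_\alpha=\omega+kh,\qquad v_\alpha=\omega-kh,\qquad g_\alpha=g_{\omega,k}(x)=\frac{\prod_{i=1}^kN_\omega\big((k+1-2i)h\big)}{2\,\{k-1\}!\,\{k\}!}.$$
A finite set $S$ of such pairs is the same as a quadruple of strict partitions. We write $|S|$ for the sum of its $k$'s.

\begin{definition}\label{def Zd}
We define $Z_d(x)=\sum_{|S|=d}C_S$, where
$$C_S=\prod_{\alpha\in S}\frac{g_\alpha}{[u_\alpha-v_\alpha]}\prod_{\{\alpha,\beta\}\subset S}\frac{[u_\alpha-u_\beta][v_\alpha-v_\beta]}{[u_\alpha-v_\beta][v_\alpha-u_\beta]}.$$
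The second product is over two-element subsets.
\end{definition}

Each $g_\alpha$ is entire in $x$, and is invariant under permutations and even sign changes of the coordinates. So $Z_d$ is entire and $W(D_8)$-invariant.

Until Section \ref{sec convergence}, we work with formal series in $Q$ whose coefficients are meromorphic functions of $w\in\C$. Statements about poles and residues are meant coefficientwise. The next lemma is the usual formula for a Baker--Akhiezer function of solitons on an elliptic background.

\begin{lemma}\label{residues}
For any constants $m_\alpha$ and any $\zeta\in\C[[Q]]$, the series
$$f(w)=\sum_SQ^{|S|}C_S\,[\zeta+|S|\delta-w]\prod_{\alpha\in S}m_\alpha\frac{[w-v_\alpha]}{[w-u_\alpha]}$$
transforms under $\Omega$ in the same way as $[\zeta-w]$. Its poles are simple, lie in the sets $u_\alpha+\Omega$, and satisfy
$$\Res_{u_\alpha}f=m_\alpha\,Q^kg_\alpha\,f(v_\alpha),\qquad\alpha=(\omega,k).$$
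\end{lemma}
\begin{proof}
In each term, the sum of the displayed zeros minus the sum of the displayed poles is $\zeta$. This gives the first claim. If $\alpha\notin S$, then by the definition of $C_S$, the residue at $u_\alpha$ of the term $S\cup\{\alpha\}$ is $m_\alpha Q^kg_\alpha$ times the value at $v_\alpha$ of the term $S$. The terms containing $\alpha$ vanish at $v_\alpha$.
\end{proof}

These residue conditions will play the role of the operator equations in \eqref{cluster}.

\begin{definition}\label{def wavefunction}
A \emph{wavefunction} for $x$, with exponent $\xi\in Q\,\C[[Q]]$, is a series $\Psi(w)=1+O(Q)$ such that:
\begin{enumerate}
\item $\Psi(w+\lambda)=e^{-\eta(\lambda)\xi}\,\Psi(w)$ for $\lambda\in\Omega$;
\item the poles of $\Psi$ are simple, lie in the sets $u_\alpha+\Omega$, and $\Res_{u_\alpha}\Psi=Q^kg_\alpha\Psi(v_\alpha)$ for every $\alpha=(\omega,k)$.
\end{enumerate}
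\end{definition}

\begin{proposition}\label{uniqueness}
For every $x$ there is a wavefunction, unique up to a factor in $1+Q\,\C[[Q]]$. Its exponent is the unique root in $Q\,\C[[Q]]$ of
\begin{equation}\label{root}
\sum_{d\ge0}Q^dZ_d(x)\,[\xi+d\delta]=0 .
\end{equation}
Moreover, the exponent determines all the numbers $Z_d(x)$.
\end{proposition}
\begin{proof}
Write $\xi=\sum\xi_dQ^d$. For $d\geq1$, the coefficient of $Q^d$ in \eqref{root} is $\xi_d+[d\delta]Z_d$, plus a polynomial in the $\xi_e$ and $Z_e$ with $e<d$. As $[d\delta]\ne0$, each of the two sequences determines the other.

For existence, let $\xi$ be this root, and fix a generic $w_0$. Apply Lemma \ref{residues} with $\zeta=\xi+w_0$ and $m_\alpha=[w_0-u_\alpha]/[w_0-v_\alpha]$. Then $f(w_0)$ is the left side of \eqref{root}, so it vanishes. Thus $\Psi(w)=f(w)/[w_0-w]$ has no pole at $w_0$, and is a wavefunction.

For uniqueness, let $\Psi$ and $\widetilde\Psi$ be wavefunctions, both rescaled to equal $1$ at $w_0$. Suppose that they and their exponents agree modulo $Q^d$, and let $\Delta(w)$ be the coefficient of $Q^d$ in $\Psi-\widetilde\Psi$. By (1), we have $\Delta(w+\lambda)-\Delta(w)=-\eta(\lambda)(\xi_d-\widetilde\xi_d)$. By (2), $\Delta$ is then entire. So $\Delta+(\xi_d-\widetilde\xi_d)\,\sigma'/\sigma$ is an elliptic function with at most one simple pole, hence is constant. It follows that $\xi_d=\widetilde\xi_d$ and $\Delta=0$.
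\end{proof}

\section{Mutation of the wavefunction}

The group $W$ is generated by $W(D_8)$ and the reflection in $\frac12(1,\dots,1)$. This reflection is
$$x'_j=x_j-\kappa,\qquad\kappa=\tfrac14(x_1+\dots+x_8).$$
In this section $x$ is generic; in particular $2\kappa\notin\Omega+\Z\delta$.

\begin{construction}\label{intertwiner}
We define a formal difference operator by
$$(\mathcal E\Psi)(w)=\sum_{k\ge0}Q^k\,b_k(w)\,\Psi(w-\kappa-k\delta),$$
where
$$b_k(w)=\frac{(-1)^k\prod_{i=0}^{k-1}[2\kappa+i\delta]}{\{k\}!}\ \prod_{i=1}^k\frac{N_0\big(w-\kappa-(2i-1)h\big)}{[2w-i\delta]\,[2w-2\kappa-(k+i-1)\delta]}.$$
\end{construction}

\begin{remark}
For trigonometric $[z]$, the second product tends to a constant as $q^w\to0$. The $q$-binomial theorem then sums $\mathcal E$, up to the shift by $\kappa$, to a ratio of two $q$-dilogarithms on parallel curves. So $\mathcal E$ is an elliptic form of a mutation followed by the inverse of a parallel one. The operator itself is essentially known: up to gauge it is Spiridonov's elliptic Fourier transformation \cite{Spiridonov}, in the formal version used by Rains \cite{Rains-nc}. Ruijsenaars used the corresponding kernel to find the $E_8$ symmetry of the spectrum of van Diejen's operator \cite{Ruijsenaars}. We check directly what we need.
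\end{remark}

\begin{lemma}\label{b lemma}
Each $b_k$ is elliptic. For $k\ge0$, $m\ge1$ and $l=k+m$, we have
\begin{align}
\Res_{\omega+\kappa+(k+l)h}b_l&=-g_{\omega,m}(x)\;b_k\big(\omega+\kappa+(k+l)h\big),\label{old}\\
\Res_{\omega+mh}b_l&=g_{\omega,m}(x')\;b_k(\omega-mh).\label{new}
\end{align}
\end{lemma}
\begin{proof}
Consider the sigma functions in $b_k$ which depend on $w$. The $8k$ arguments in the numerator add up to $8kw-4k\kappa-4k^2\delta$. This is twice the sum of the $2k$ arguments in the denominator. By \eqref{quasi}, it follows that $b_k$ is elliptic. It also follows that $b_k(\omega+w)$ is given by the formula for $b_k(w)$, with $N_0$ replaced by $N_\omega$. So the computation is the same for every $\omega$.

Put
$$D=\prod_{i=k}^{l-1}[2\kappa+i\delta],\qquad M=2\,\{m-1\}!\,\{m\}!,\qquad T=\frac{\{l\}!}{\{k\}!}.$$
We divide the residue of $b_l$ by the stated value of $b_k$, and record the contribution of each group of factors:
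$$\renewcommand{\arraystretch}{1.3}
\begin{array}{l|c|c}
&\text{in \eqref{old}}&\text{in \eqref{new}}\\ \hline
\text{the constant}&(-1)^mD/T&(-1)^mD/T\\
\text{the factors }N_\omega&M\,g_{\omega,m}(x)&M\,g_{\omega,m}(x')\\
\text{the factors }[2w-i\delta]^{-1}&1/D&T/M\\
\text{the factors }[2w-2\kappa-\cdots]^{-1}&(-1)^{m-1}T/M&(-1)^m/D
\end{array}$$
For instance, take the last entry under \eqref{old}. In $b_k$, the arguments are $l\delta,\dots,(m+1)\delta$. In $b_l$ they are $k\delta,\dots,0,\dots,(1-m)\delta$, and the vanishing one contributes $1/2$ to the residue. For the second row, the extra factors of $b_l$ are those with $i>k$ in \eqref{old}, and those with $i\le m$ in \eqref{new}. Multiplying down the columns proves the lemma.
\end{proof}

\begin{proposition}\label{mutation}
If $\Psi$ is a wavefunction for $x$, then $\mathcal E\Psi$ is a wavefunction for $x'$, with the same exponent.
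\end{proposition}
\begin{proof}
We have $b_0=1$, and the $b_k$ are elliptic. So $\mathcal E\Psi=1+O(Q)$, and condition (1) is preserved. Modulo $\Omega$, the possible poles are simple and fall into two disjoint families: the points $\omega+\kappa+nh$ and the points $\omega+mh$, with $n,m\ge1$.

Consider $w=\omega+\kappa+nh$. The $k$-th term has a pole coming from $\Psi$ when $2k<n$. The $l$-th term has a pole coming from $b_l$ when $l\le n<2l$. The equation $k+l=n$ pairs off these two sets of terms. With $m=l-k$, the residues of a pair add up to
$$Q^l\,\Psi(\omega-mh)\,\big(g_{\omega,m}(x)\,b_k(w)+\Res\nolimits_wb_l\big).$$
This vanishes by \eqref{old}.

At $w=\omega+mh$, the singular terms are those with $l=k+m$ and $k\ge0$. By \eqref{new}, the residue is
$$\sum_{k\ge0}Q^{k+m}g_{\omega,m}(x')\,b_k(\omega-mh)\,\Psi(\omega-mh-\kappa-k\delta)=Q^mg_{\omega,m}(x')\,(\mathcal E\Psi)(\omega-mh).$$
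This is condition (2) for $x'$.
\end{proof}

\begin{theorem}\label{elliptic invariance}
Each $Z_d(x)$ is $W$-invariant.
\end{theorem}
\begin{proof}
By Propositions \ref{uniqueness} and \ref{mutation}, $Z_d(x')=Z_d(x)$ for generic $x$. By continuity, this holds for all $x$.
\end{proof}

\section{The elliptic Painlev\'e equation}

\begin{theorem}\label{elliptic theorem}
If $\delta$ is not torsion in $\C/\Omega$, the series \eqref{elliptic formula} satisfies \eqref{hirota}, for all frames and all $x$ and $s$, in $\C[[Q]]$.
\end{theorem}
\begin{proof}
By Theorem \ref{elliptic invariance} and Lemma \ref{one frame}, it is enough to treat the frame $\epsilon_1,\epsilon_2,\epsilon_3$. We may take $x$ generic. We will exhibit the three products $\tau(x\pm\delta\epsilon_j)$ as values of one theta function of order two.

Let $f$ be the series of Lemma \ref{residues}, with $\zeta=s-(x|x)/2\delta$ and $m_{\omega,k}=e^{\eta(\omega)k\delta}$. Since $[t]_\omega$ is a constant multiple of $e^{\eta(\omega)t}[t-\omega]$, we have
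$$m_\alpha\frac{[w-v_\alpha]}{[w-u_\alpha]}=\frac{[w+kh]_\omega}{[w-kh]_\omega}.$$
At $w=h+x_j$, this is the factor by which $g_\alpha$ changes under $x\mapsto x+\delta\epsilon_j$. Under the same shift, $\zeta$ becomes $\zeta-w$. The opposite shift corresponds in the same way to $w=h-x_j$, by the parity of $[t]_\omega$. Therefore
\begin{equation}\label{shifts}
\tau(x+\delta\epsilon_j)=f(h+x_j),\qquad\tau(x-\delta\epsilon_j)=f(h-x_j).
\end{equation}

Now put
$$R(w)=\frac{\prod_{j=1}^8[w+x_j][w-x_j]}{[2w-\delta]\,[2w]^2\,[2w+\delta]},$$
$$F(w)=f(h+w)f(h-w)-Q^2R(w)\,f(-h+w)f(-h-w).$$
The function $R$ is elliptic, so $F$ transforms under $\Omega$ like $[w]^2$. We claim that $F$ is entire. We need only examine the points of $\omega+\Z h$, for each $\omega$.

Fix $\omega$, and let $\phi(t)=e^{-\eta(\omega)t}f(\omega+t)$. On $\Z h$, this has poles only at the $kh$ with $k\ge1$, and
$$\Res_{kh}\phi=Q^kg_{\omega,k}\,\phi(-kh).$$
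Also, $f(-\omega+t)$ is a constant multiple of $e^{-\eta(\omega)t}\phi(t)$. So $F(\omega+t)$ is a constant multiple of $e^{2\eta(\omega)t}$ times the even function
\begin{equation}\label{wronskian}
\phi(h+t)\,\phi(h-t)-Q^2\,\frac{N_\omega(t)N_\omega(-t)}{[2t-\delta][2t]^2[2t+\delta]}\,\phi(-h+t)\,\phi(-h-t).
\end{equation}
The fraction here is $R(\omega+t)$. It suffices to check regularity at $t=jh$ for $j\ge0$. From the definition of the weights,
\begin{gather*}
g_{\omega,1}^2=-\lim_{t\to0}t^2R(\omega+t),\qquad g_{\omega,2}=\Res_{t=h}R(\omega+t),\\
g_{\omega,j+1}=R(\omega+jh)\,g_{\omega,j-1}\qquad(j\ge2).
\end{gather*}
By the first identity, the double poles of the two terms of \eqref{wronskian} at $t=0$ cancel. No simple pole remains there, by evenness. At $t=jh$ with $j\ge1$, both terms have simple poles. The other two identities show that each has residue
$$Q^{j+1}g_{\omega,j+1}\,\phi\big({-(j+1)h}\big)\,\phi\big({-(j-1)h}\big).$$
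This proves the claim.

Entire functions which transform like $[w]^2$ are spanned by the products $[w\pm A]$, for $A\in\C$. The three-term relation for $\sigma$ therefore gives
$$[x_2\pm x_3]\,F(x_1)+[x_3\pm x_1]\,F(x_2)+[x_1\pm x_2]\,F(x_3)=0.$$
Finally $R(x_j)=0$, so $F(x_j)=\tau(x\pm\delta\epsilon_j)$ by \eqref{shifts}.
\end{proof}

\section{Convergence, and counting parameters}\label{sec convergence}

Write $\|z\|$ for the distance from $z$ to $\Omega$. We call $\delta$ \emph{Diophantine} if there are $c,\nu>0$ with $\|k\delta\|\ge c\,k^{-\nu}$ for all $k\ge1$. Almost every $\delta$ is Diophantine.

\begin{theorem}\label{convergence}
Let $\delta$ be Diophantine. On any compact set of values of $(x,s)$, the series \eqref{elliptic formula} converges absolutely and uniformly for sufficiently small $|Q|$.
\end{theorem}
\begin{proof}
We write $C$ for various constants, depending only on $\Omega$, $\delta$ and the compact set.

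The integers $j\ge0$ with $\|j\delta\|<\varepsilon$ include $0$, and are spaced at least $(c/2\varepsilon)^{1/\nu}$ apart. So at most $k(2\varepsilon/c)^{1/\nu}$ of them lie in $\{1,\dots,k\}$. Integrating against $d\varepsilon/\varepsilon$ over $(0,1)$, we find
$$\prod_{j=1}^k\|j\delta\|^{-1}\le C^k .$$
As $R$ is elliptic, for $j\ge2$ we have
$$|R(\omega+jh)|\le C\,\|(j-1)\delta\|^{-1}\,\|j\delta\|^{-2}\,\|(j+1)\delta\|^{-1}.$$
The recursion $g_{\omega,j+1}=R(\omega+jh)g_{\omega,j-1}$ now gives $|g_{\omega,k}|\le C^k$.

Let $\zeta=s-(x|x)/2\delta$. Frobenius' determinant formula \cite{Frobenius} says that
$$C_S\,[\zeta+|S|\delta]=[\zeta]\,\det\Big(g_\alpha\,\frac{[\zeta+u_\alpha-v_\beta]}{[\zeta]\,[u_\alpha-v_\beta]}\Big)_{\alpha,\beta\in S}.$$
Suppose first that $\zeta$ is bounded away from $\Omega$. By \eqref{quasi}, we have $|[\zeta+w]/[w]|\le Ce^{C|w|}/\|w\|$. If $\alpha=(\omega,k)$ and $\beta=(\omega',k')$, then $2\|u_\alpha-v_\beta\|\ge\|(k+k')\delta\|$. So the $(\alpha,\beta)$ entry is at most $C^{k+k'}$ in absolute value.

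A set $S$ with $|S|=d$ has at most $\sqrt{8d}$ elements, so the determinant has at most $C^d$ terms. There are at most $16^d$ such sets. Hence the coefficient of $Q^d$ in \eqref{elliptic formula} is bounded by $C^{d+1}$. The maximum principle in $\zeta$ extends this bound to $\zeta$ near $\Omega$.
\end{proof}

The equations \eqref{hirota} only relate values of $\tau$ on a single coset $x_0+\delta\Lambda$. They are preserved by multiplying $\tau$ by the exponential of an affine function plus a multiple of $(x|x)$. Modulo these rescalings, the generic solutions on a coset form a surface, Sakai's space of initial conditions \cite{Sakai, KMNOY}. We check that our solutions depend effectively on two parameters.

In the elliptic case we expand in $s,Q$ along $Q=0$. In the $q$-difference case, \eqref{q formula} is a power series in $t_\pm=s^{\pm1}Q^{1/2}$, and we use these as the parameters, expanding at $t_\pm=0$.

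\begin{proposition}\label{parameters}
For generic $x_0$, and generic $s$ in the elliptic case, the two first derivatives of $\log\tau$ in the parameters are linearly independent on $x_0+\delta\Lambda$, modulo polynomials of degree at most two.
\end{proposition}
\begin{proof}
Independence is witnessed by a determinant which is meromorphic in $x_0$ and $s$. So it is enough to show that one such determinant is not identically zero.

In the $q$-difference case, the derivatives are constant multiples of $q^{\mp(x|x)/2}$. Restrict them, together with $1,n,n^2$, to the points $x_0+n\rho$ with $0\le n\le4$. The determinant is a Laurent polynomial in $q^{(x_0|\rho)}$. Its top coefficient is a nonzero multiple of a Vandermonde determinant.

In the elliptic case, the derivatives are $\sigma'(\zeta)/[\zeta]$ and $Z_1(x)[\zeta+\delta]/[\zeta]$, where
\begin{equation}\label{Z1}
Z_1(x)=\frac1{2[\delta]^2}\sum_\omega\prod_{j=1}^8[x_j]_\omega .
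\end{equation}
Take $y=(0,y_2,\dots,y_8)$, otherwise generic. The points $y^\pm=y\pm\delta\epsilon_1$ lie in one coset and have the same $\zeta$. As $s$ varies, this $\zeta$ passes through $0$. There, the values of the two derivatives at $(y^+,y^-)$ have poles, with residues $(1,1)$ and $[\delta]\,(Z_1(y^+),Z_1(y^-))$. These vectors are independent, because
$$Z_1(y^+)-Z_1(y^-)=[\delta]^{-1}[y_2]\cdots[y_8]\ne0 .$$
For this value of $s$, we have $\zeta\notin\Omega$ at every point of the coset off the line through $y^\pm$. Among these points, choose a set on which polynomials of degree at most two interpolate uniquely. On this set together with $y^\pm$, the determinant has a double pole in $s$, so is nonzero.
\end{proof}

\appendix
\section{Relation to curve counting}\label{counting}

In Definition \ref{def Z}, the coefficient of $Q$ comes from the triples with sizes $(1,1,1)$, $(3,0,0)$, $(0,3,0)$ and $(0,0,3)$. By Lemma \ref{two orientations} and \eqref{commutator}, their contributions are $[1]^{-2}$ times
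$$[1]^2+\sum_{i,j}q^{x_i-x_j},\qquad\sum_{i<j<k}q^{x_i+x_j+x_k},\qquad\sum_{i<j<k}q^{-x_i-x_j-x_k},\qquad q+1+q^{-1}.$$
Writing $\chi$ for the character of the adjoint representation of $E_8$, we get
$$Z(Q,x)=1+\frac{\chi(x)+2q+2q^{-1}}{[1]^2}\,Q+\cdots .$$
At $x=0$ the numerator is $252+2[1]^2$. After $Q\mapsto-Q$, this matches the degree one Gopakumar--Vafa numbers of the local del Pezzo surface of degree one, namely $252$ in genus zero and $-2$ in genus one. The pairs $(r,d)$ in Definition \ref{def Z} and in \eqref{second chart} are the ranks and degrees in two of the three-block exceptional collections on that surface \cite{KN}.

In the elliptic case, \eqref{Z1} is, up to normalization, the theta function of the $E_8$ lattice divided by $[\delta]^2$. This is the elliptic genus of one E-string \cite{KMV}, and Theorem \ref{elliptic invariance} for $d=1$ amounts to Riemann's quartic theta relation.

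We expect $Z_d$ to be the unrefined elliptic genus of $d$ E-strings. In \cite{KKLPV}, that genus is expressed by $O(d)$ integrals in which only the $D_8$ symmetry is manifest. Sums over quadruples of partitions were obtained for related unrefined integrals in \cite{NZ}. We have not proved that those integrals equal $Z_d$.

\end{document}
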